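\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
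\newcommand{\bo}[1]{\boldsymbol{#1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\Res}{Res}

\title[Error terms for algebraic $S$-integers]{Error terms for algebraic $S$-integers of fixed degree and bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Barroero counted the $S$-integral points of bounded height over a number field $k$, and the algebraic $S$-integers of bounded height and fixed degree over $k$, with error terms that save one logarithm. We obtain a power saving in both problems, for every $k$ and $S$, with the exponent $2/([k:\Q]+1)$ of Landau's ideal theorem. The main term is explicit, and it is necessarily discontinuous once $S$ contains a finite place. We also give an expansion in powers of the logarithm of the height and identify the exact exponent of its error term. This exponent lies between $L-\omega$ and $L-(\omega+1)/2$, where $S$ has $L$ finite places lying above $\omega$ rational primes.
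\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the size of the error in two asymptotic formulas for $S$-integers of bounded height. The height is always the absolute multiplicative Weil height $H$ on $\overline{\Q}^n$; see Section \ref{prelim}.

We fix a number field $k$ of degree $m$, with $r$ real places, $s$ complex places and discriminant $\Delta_k$. We also fix a finite set $S$ of places of $k$ that includes the set $S_\infty$ of archimedean places, and we write $\cO_S$ for the ring of $S$-integers. For positive integers $n$ and $e$, let $\cO_S(n,e)$ consist of the points of $\overline{k}^n$ whose coordinates are integral over $\cO_S$ and generate an extension of $k$ of degree $e$. The number of such points of height at most $\cH$ is denoted by $N(\cO_S(n,e),\cH)$.

Most earlier work concerns $S=S_\infty$. Chern and Vaaler \cite{CV} treated $k=\Q$ and $n=1$, Grizzard and Gunther \cite{GG} made the error in this case explicit, and Barroero \cite{Ba14} treated $n=1$ over any $k$. Widmer \cite{Wi} found a polynomial $P$ of degree $r+s-1$ such that
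\begin{equation}\label{widmer}
N(\cO_{S_\infty}(n,1),\cH)=\cH^{mn}P(\log \cH)+O\left(\cH^{mn-1}(\log\cH)^{r+s-1}\right).
\end{equation}
He proved a similar formula for $e>1$ when $n$ is large in terms of $e$. Dietmann, Shankar and Widmer \cite{DSW} recently settled $k=\Q$, $e=2$ for all $n$.

For general $S$, the leading term for $e=1$ falls within the work of Chambert-Loir and Tschinkel \cite{CLT12}. Barroero \cite[Theorems 1.1 and 1.2]{Ba15} showed that, if $|S|>1$, then
\begin{align}
N(\cO_S(n,1),\cH)&=c\,\cH^{mn}(\log\cH)^{|S|-1}+O\left(\cH^{mn}(\log\cH)^{|S|-2}\right),\label{bar1}\\
N(\cO_S(1,e),\cH)&=c'\,\cH^{me^2}(\log\cH)^{|S|-1}+O\left(\cH^{me^2}(\log\cH)^{|S|-2}\right),\label{bar2}
\end{align}
with explicit constants $c$ and $c'$. He pointed out that this falls short of a multiterm expansion such as \eqref{widmer}. Our first two theorems replace \eqref{bar1} and \eqref{bar2} by formulas with a power saving. The third describes to what extent an expansion like \eqref{widmer} survives when $S\neq S_\infty$.

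Let $\fp_1,\dots,\fp_L$ be the prime ideals attached to the finite places of $S$, and let $p_1,\dots,p_\omega$ be the distinct rational primes below them. Let $\cI_S$ be the set of non-zero ideals of $\cO_k$ with no prime factors other than the $\fp_l$. We write $\fN$ for the norm and put
$$
J_n(\A)=\fN(\A)^n\prod_{\fp\mid\A}\left(1-\fN(\fp)^{-n}\right).
$$
To a rational function $\Phi$ whose poles are positive integers, the largest being $n$, we attach the functions
\begin{equation}\label{defV}
U_\Phi(T)=\sum_{j=1}^n\Res_{z=j}\frac{\Phi(z)T^z}{z},\qquad
V_\Phi(X)=\sum_{\substack{\A\in\cI_S\\ \fN(\A)\le X}}J_n(\A)\,U_\Phi\!\left(\frac{X}{\fN(\A)}\right).
\end{equation}
Thus $U_\Phi$ is a polynomial in $T$ and $\log T$, and the last sum has only $O((\log X)^L)$ terms. With $M=\lfloor (n-1)/2\rfloor$, the two rational functions that we need are
\begin{align*}
\Phi_n(z)&=\left(\frac{2^r(2\pi)^s}{\sqrt{|\Delta_k|}}\right)^{n}\left(\frac{z}{z-n}\right)^{r+s},\\
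\Psi_n(z)&=\left(\frac{2^s}{\sqrt{|\Delta_k|}}\right)^{n}
\left(2^n\prod_{j=1}^{M}\Big(\frac{2j}{2j+1}\Big)^{n-2j}\prod_{j=0}^M\frac{z}{z-n+2j}\right)^{r}
\left(\frac{\pi^n}{n!}\prod_{j=1}^n\frac{z}{z-j}\right)^{s}.
\end{align*}
Unless stated otherwise, implied constants may depend on $k$, $S$, $n$, $e$ and on the exponents $\eps$ and $\theta$.

\begin{theorem}\label{thmvect}
For every $n\geq1$ and $\eps>0$ we have, for $\cH\geq 2$,
$$
N(\cO_S(n,1),\cH)=V_{\Phi_n}(\cH^m)+O\left(\cH^{mn-\frac{2m}{m+1}+\eps}\right).
$$
\end{theorem}

\begin{theorem}\label{thmint}
For every $e\geq1$ and $\eps>0$ we have, for $\cH\geq 2$,
$$
N(\cO_S(1,e),\cH)=e\,V_{\Psi_e}(\cH^{me})+O\left(\cH^{me^2-\frac{2me}{m+1}+\eps}\right).
$$
\end{theorem}

In terms of $X=\cH^m$, respectively $X=\cH^{me}$, the saving is $X^{2/(m+1)-\eps}$, as in Landau's estimate for the number of ideals of norm at most $X$ \cite{La}. For $m\geq2$ this improves on \eqref{widmer} and on \cite{Ba14} even when $S=S_\infty$. For $k=\Q$ both exponents are best possible, apart from $\eps$, for every $S$ (see Section \ref{deduce}). We do not claim this for $m\geq 2$. Indeed, Theorem \ref{thmvect} contains the Gauss circle problem, where sharper bounds are classical.

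To discuss multiterm expansions we treat the two problems together. Let either
\begin{equation}\label{cases}
\cN(X)=N\big(\cO_S(n,1),X^{\frac1m}\big),\ \ \Phi=\Phi_n,\qquad\text{or}\qquad
\cN(X)=\tfrac1n N\big(\cO_S(1,n),X^{\frac1{mn}}\big),\ \ \Phi=\Psi_n.
\end{equation}
We set
\begin{equation}\label{defP}
G(z)=\frac{\Phi(n+z)}{n+z}\prod_{l=1}^L\frac{1-\fN(\fp_l)^{-n-z}}{1-\fN(\fp_l)^{-z}},\qquad
P(y)=\Res_{z=0}G(z)\ee^{zy}.
\end{equation}
The polynomial $P$ has degree $|S|-1$. Let $\|\cdot\|$ be the distance to the nearest integer. For $L\geq1$, we define $\vartheta(S)$ as the infimum of the real numbers $\theta$ such that
\begin{equation}\label{deftheta}
t\prod_{l=1}^L\big(\sigma+\|t\log\fN(\fp_l)\|\big)\gg\sigma^{1+\theta}\qquad\text{for all real $t\geq1$ and $0<\sigma\le1$.}
\end{equation}

\begin{theorem}\label{thmlog}
Suppose $L\geq1$. In both cases of \eqref{cases} the following hold.
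\begin{enumerate}[\upshape(i)]
\item The estimate
$$
\cN(X)=X^nP(\log X)+O\left(X^n(\log X)^{\theta}\right)\qquad(X\geq2)
$$
is true for every $\theta>\vartheta(S)$ and for $\theta=L-1$. It is false for every $\theta<\vartheta(S)$.
\item We have
$$
L-\omega\le\vartheta(S)\le L-\frac{\omega+1}{2}.
$$
\item There is no continuous function that differs from $\cN(X)$ by $o\left(X^n(\log X)^{L-\omega}\right)$.
\end{enumerate}
\end{theorem}

So the first $r+s+\lfloor\omega/2\rfloor$ terms of $P$ give a valid expansion, where \eqref{bar1} and \eqref{bar2} give one term. On the other hand, by (iii) the literal analogue of \eqref{widmer} is false for every $S\neq S_\infty$. If $\omega=1$, the error is $O(X^n(\log X)^{L-1})$ and this is sharp. The upper bound in (ii) comes with ineffective constants.

Let us return to two examples from \cite{Ba15}. The ring $\Z[1/p]$ has
$$
2\cH\left(1+\Big(1-\frac1p\Big)\Big\lfloor\frac{\log\cH}{\log p}\Big\rfloor\right)+O(\cH^\eps)
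$$
elements of height at most $\cH$. For $k=\Q$ and $S=\{\infty,2,3\}$ we obtain
$$
N(\cO_S(1,2),\cH)=\cH^4\left(\frac{32(\log\cH)^2}{3\log2\log3}+\Big(\frac{20}{3\log2}+\frac{80}{9\log3}\Big)\log\cH+O\left((\log\cH)^{\frac12+\eps}\right)\right).
$$

As in \cite{Ba15}, M\"obius inversion reduces Theorems \ref{thmvect} and \ref{thmint} to counting lattice points in semialgebraic sets. As in \cite{Wi}, we cut these sets into pieces and rescale each piece. We then replace the boundary locally by hyperplanes, in the manner of Voronoi and van der Corput. No curvature is assumed. Instead, we use that each face of the boundary is invariant under a large torus, which prevents its normals from concentrating near the dual lattice.

The oscillation of non-archimedean volumes was observed in \cite{CLT10}. The link between lattice points in simplices and Diophantine approximation, which underlies Theorem \ref{thmlog}(i), goes back to Hardy and Littlewood \cite{HL}; see Skriganov \cite{Sk} for higher dimensions. The upper bound in (ii) rests on the method by which OpenAI \cite{OA} proved that $\pi$ has irrationality exponent $2$. That method was applied to a single logarithm by Liu, Jiang and Zhang \cite{LJZ}, and to linear forms in logarithms of rational numbers by Chudnovsky \cite{Ch}. We need a multiplicative variant as an auxiliary result, and we prove it in full.

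We expect that $\vartheta(S)=L-\omega$ always, but we have proved this only for $\omega=1$. For $\omega=2$ the definition gives $\vartheta(S)=L-1-1/(\mu-1)$, where $\mu$ is the irrationality exponent of $\log p_1/\log p_2$. So already in this case the expected error term is equivalent to $\mu=2$, which to our knowledge is open.

\section{Preliminaries}\label{prelim}

For $v\in S_\infty$ let $k_v=\R$ or $\C$ be the completion and put $d_v=[k_v:\R]$. We embed $k$ in the Euclidean space $k_\infty=\prod_{v\mid\infty}k_v\cong\R^m$, and we write $\bo x_v\in k_v^n$ for the component at $v$ of a point $\bo x\in k_\infty^n$. The \emph{denominator} of $\bo a\in k^n$ is the integral ideal $\mathfrak D(\bo a)=(\cO_k+a_1\cO_k+\dots+a_n\cO_k)^{-1}$. The height is given by
$$
H(\bo a)^m=\fN(\mathfrak D(\bo a))\prod_{v\mid\infty}\max\{1,|\bo a_v|_\infty\}^{d_v},
$$
where $|\cdot|_\infty$ is the maximum norm. It does not change when $k$ is enlarged. A point $\bo a$ lies in $\cO_S^n$ exactly when $\mathfrak D(\bo a)\in\cI_S$.

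A semialgebraic set has \emph{complexity} at most $C$ if it is defined by sign conditions on at most $C$ real polynomials of degree at most $C$. By the Tarski--Seidenberg principle, a fixed first-order formula with real parameters, applied to sets of bounded complexity, defines a set of bounded complexity. We use three standard facts. In them, all bounds depend only on the complexity, the ambient dimension and the integer $p$.

\begin{enumerate}[(S1)]
\item A semialgebraic set of dimension at most $d$ in a ball of radius $R$ can be covered by $O((R/\rho)^d)$ balls of radius $\rho\le R$. Its $d$-dimensional measure is $O(R^d)$. See \cite[Chapter 5]{YC}.
\item A semialgebraic set in a ball of radius $R$ has $O(1)$ connected components. Two points of one component are joined inside it by a piecewise smooth path of length $O(R)$. See \cite[Chapter 4]{YC}.
\item Let $B\subset\R^D$ be bounded and semialgebraic, and let $p\geq2$. Then $\partial B$ is the disjoint union of a set of dimension at most $D-2$ and of $O(1)$ sets $\Gamma$, all of bounded complexity. After a permutation of the coordinates, each $\Gamma$ is the graph of a $C^p$ function $f$ on an open set $\Omega\subset\R^{D-1}$, with $|\partial_if|\le1$ for all $i$. The distributional gradient of $1_B$ is a linear combination, with coefficients in $\{0,\pm1\}$, of the measures $\nu\,dA$ on these graphs. Here $\nu$ is the upward unit normal and $dA$ is the area.
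\end{enumerate}
To obtain (S3), divide the smooth $(D-1)$-dimensional part of $\partial B$ according to which coordinate of the normal is largest and which sides belong to $B$. Apply $C^p$ cell decomposition \cite[Chapter 7]{vdD} with that coordinate last, and then the Gauss--Green theorem.

\section{A generalization}

We now state the three results from which the theorems of the introduction will be derived. Fix positive integers $\kappa_1,\dots,\kappa_n$ and put
\begin{equation}\label{action}
c\cdot\bo z=(c^{\kappa_1}z_1,\dots,c^{\kappa_n}z_n).
\end{equation}
This defines an action of $\C^*$ on $\C^n$, and also one of $k_\infty^*$ on $k_\infty^n$.

\begin{definition}
A function $F:\C^n\to[1,\infty)$ is \emph{graded} if $|\bo z|_\infty\ll F(\bo z)$ and $F=\max\{F_0,\dots,F_J\}$, where $F_0=1$ and each $F_j$ is a non-negative continuous semialgebraic function with $F_j(c\cdot\bo z)=|c|^jF_j(\bo z)$.
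\end{definition}

Given a graded $F$, we define
$$
h_F(\bo a)=\fN(\mathfrak D(\bo a))\prod_{v\mid\infty}F(\bo a_v)^{d_v},\qquad
N_F(X)=\left|\{\bo a\in\cO_S^n:h_F(\bo a)\le X\}\right|.
$$
We also set
$$
Z(T)=\Big\{\bo x\in k_\infty^n:\prod_{v\mid\infty}F(\bo x_v)^{d_v}\le T\Big\},\qquad
U(T)=\left(\frac{2^s}{\sqrt{|\Delta_k|}}\right)^n\Vol Z(T),
$$
and $V(X)=\sum_{\A\in\cI_S}J_n(\A)U(X/\fN(\A))$. Note that $U(T)=0$ for $T<1$, and that $U$ and $V$ are non-decreasing and right-continuous. Implied constants may now depend on $F$.

\begin{theorem}\label{mainthm}
For every graded $F$ and every $\eps>0$ we have, for $X\geq1$,
$$
N_F(X)=V(X)+O\left(X^{n-\frac2{m+1}+\eps}\right).
$$
\end{theorem}

For the second result we assume that, for $\Re z>n$,
\begin{equation}\label{hyp}
\Phi(z):=\left(\frac{2^s}{\sqrt{|\Delta_k|}}\right)^n\prod_{v\mid\infty}\int_{k_v^n}F(\bo x)^{-d_vz}\,d\bo x=c_F\prod_{j=1}^n\left(\frac z{z-j}\right)^{b_j},
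\end{equation}
where $c_F>0$, the $b_j$ are non-negative integers and $b_n=r+s$. By Fubini's theorem, $\Phi(z)/z=\int_1^\infty U(T)T^{-z-1}dT$. Partial fractions and the uniqueness of Mellin transforms then give
\begin{equation}\label{UV}
U(T)=U_\Phi(T)\quad(T\geq1),\qquad U(1)=c_F,\qquad V=V_\Phi .
\end{equation}
In particular $V(X)\ll X^n(1+\log X)^{|S|-1}$ for $X\geq1$. Let $G$ and $P$ be as in \eqref{defP}.

\begin{theorem}\label{volthm}
Suppose that \eqref{hyp} holds and that $L\geq1$. Put $E(y)=\ee^{-ny}V(\ee^y)-P(y)$. As $y\to\infty$, the bound $E(y)=O(y^\theta)$ holds for every $\theta>\vartheta(S)$ and for $\theta=L-1$, and it holds for no $\theta<\vartheta(S)$. Moreover, $E$ has jumps of size $\gg y^{L-\omega}$ at arbitrarily large $y$.
\end{theorem}

The last ingredient is the following auxiliary inequality.

\begin{theorem}\label{dioph}
Let $p_1,\dots,p_\omega$ be distinct primes and let $\eps>0$. Then, for all integers $q\geq1$,
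$$
q\prod_{j=1}^\omega\|q\log p_j\|\gg q^{-\eps}.
$$
\end{theorem}

\section{Proof of Theorems \ref{thmvect}, \ref{thmint} and \ref{thmlog}}\label{deduce}

For Theorem \ref{thmvect} we take all $\kappa_i=1$ and $F(\bo z)=\max\{1,|\bo z|_\infty\}$. This function is graded and $h_F=H^m$. The integral in \eqref{hyp} is $2^nz/(z-n)$ at a real place and $\pi^nz/(z-n)$ at a complex place. Hence $\Phi=\Phi_n$, and the claim follows from Theorem \ref{mainthm} and \eqref{UV}.

For Theorem \ref{thmint} we identify $\bo z$ with the polynomial $x^n+z_1x^{n-1}+\dots+z_n$, with roots $\alpha_1,\dots,\alpha_n$. We take $\kappa_i=i$, so that $c$ acts by multiplying the roots by $c$, and we put
$$
F_j(\bo z)=\max_{|I|=j}\prod_{i\in I}|\alpha_i|\qquad(0\le j\le n).
$$
These functions are continuous, and they are semialgebraic by the Tarski--Seidenberg principle. Their maximum $F$ is the Mahler measure, and $|\bo z|_\infty\le2^nF(\bo z)$. So $F$ is graded. Chern and Vaaler \cite{CV} proved that, for $\Re z>n$,
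$$
\int_{\R^n}F^{-z}=2^n\prod_{j=1}^{M}\Big(\frac{2j}{2j+1}\Big)^{n-2j}\prod_{j=0}^M\frac{z}{z-n+2j},\qquad
\int_{\C^n}F^{-2z}=\frac{\pi^n}{n!}\prod_{j=1}^n\frac z{z-j}.
$$
Therefore \eqref{hyp} holds with $\Phi=\Psi_n$.

Write $h(f)$ for the value of $h_F$ at a monic polynomial $f\in k[x]$ of any degree. By Gauss's lemma $h$ is multiplicative. If $f$ is irreducible of degree $e$, then $h(f)=H(\alpha)^{me}$ for each root $\alpha$ of $f$; see \cite[Section 4]{Ba15}. Thus $N(\cO_S(1,e),\cH)$ is $e$ times the number of monic $f\in\cO_S[x]$ of degree $e$ that are irreducible over $k$ and have $h(f)\le X=\cH^{me}$.

The monic factors over $k$ of a monic polynomial in $\cO_S[x]$ lie in $\cO_S[x]$. We sort the reducible $f$ by the degree $a$ of one factor and the dyadic range of its value of $h$. By Theorem \ref{mainthm} in degrees $a$ and $e-a$, their number is
$$
\ll\sum_{a=1}^{e-1}\ \sum_{1\le2^i\le X}2^{i(a+\eps)}(2^{-i}X)^{e-a+\eps}\ll X^{e-1+2\eps}.
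$$
Since $2/(m+1)\le1$, Theorem \ref{thmint} follows from Theorem \ref{mainthm}.

Let us check that the exponents are optimal for $k=\Q$. Let $X$ be a large prime, so that $V$ is continuous at $X$. There are $\gg X^{n-1}$ points of $\Z^n$ of height exactly $X$. Likewise, the integral polynomials $x^e+a_1x^{e-1}+\dots+a_{e-1}x+X$ with $|a_i|\le X/(2e)$ have all their roots outside the closed unit disc. So they have Mahler measure $X$, and they are irreducible because $X$ is prime. These jumps show that the errors are not $o(X^{n-1})$ and $o(X^{e-1})$ respectively.

We turn to Theorem \ref{thmlog}. By what we have just shown, $X^{-n}(\cN(X)-V(X))$ is bounded by a negative power of $X$. So parts (i) and (iii) follow from Theorem \ref{volthm}. We prove (ii) without using Theorem \ref{volthm}.

Let $0<\sigma\le1$. Dirichlet's theorem gives a positive integer $a\ll\sigma^{1-\omega}$ with $\|a\log p_j/\log p_1\|\le\sigma$ for all $j$. For $t=\lceil\log p_1\rceil a/\log p_1$, the left-hand side of \eqref{deftheta} is $O(\sigma^{L+1-\omega})$. Hence $\vartheta(S)\geq L-\omega$.

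For the upper bound we may assume $1\le t\le\sigma^{-L}$, since otherwise the left-hand side of \eqref{deftheta} exceeds $1$. Let $f$ be a common multiple of the residue degrees of the $\fp_l$, and put $\delta_j=\sigma+\|ft\log p_j\|$. If $\fp_l$ lies above $p_j$, then $\sigma+\|t\log\fN(\fp_l)\|\gg\delta_j$. By Dirichlet's theorem there are positive integers $b\le2\sigma^{-1/2}$ and $q$ with $|bft-q|\le\sigma^{1/2}/2$. Then
$$
q\ll t\sigma^{-1/2},\qquad\|q\log p_j\|\ll b\delta_j+\sigma^{1/2}\ll\sigma^{-1/2}\delta_j .
$$
As $q\ll\sigma^{-L-1}$, Theorem \ref{dioph} yields $t\,\delta_1\cdots\delta_\omega\gg\sigma^{(\omega+1)/2+\eps}$ for every $\eps>0$. The remaining $L-\omega$ factors in \eqref{deftheta} are at least $\sigma$. So \eqref{deftheta} holds with $\theta=L-(\omega+1)/2+\eps$, which proves (ii).

\section{Counting lattice points}

Put $D=mn$ and fix $C\geq1$. In this section implied constants depend only on $m$, $n$, the $\kappa_i$, $C$ and $\eps$. We call $\Sigma\subset k_\infty^n$ a \emph{face} if it is semialgebraic, of complexity at most $C$ and dimension less than $D$, and is invariant under the action \eqref{action} of a group
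\begin{equation}\label{torus}
\mathbb T=\Big\{c\in k_\infty^*:\prod_{v\mid\infty}|c_v|^{a_v}=1\Big\},
\end{equation}
where the $a_v\in\{0,\dots,C\}$ are not all zero.

Let $Y\geq1$. Let $\Lambda\subset k_\infty$ be a lattice, with dual lattice $\Lambda^*$, such that
\begin{equation}\label{latt}
\det\Lambda\geq\frac1{CY},\qquad\prod_{v\mid\infty}|\eta_v|^{d_v}\geq\frac YC\quad\text{for all non-zero }\eta\in\Lambda^*.
\end{equation}

\begin{proposition}\label{count}
Let $B\subset k_\infty^n$ be a semialgebraic set of complexity at most $C$ in the ball of radius $C$ about the origin. Suppose that $\partial B$ is contained in a union of at most $C$ faces. Then
$$
|B\cap\Lambda^n|=\frac{\Vol B}{(\det\Lambda)^n}+O\left(Y^{n-\frac2{m+1}+\eps}\right).
$$
\end{proposition}

We first record some consequences of \eqref{latt}. For any $R_v>0$ we have
\begin{equation}\label{box}
\left|\{\eta\in\Lambda^*\setminus\{0\}:|\eta_v|\le R_v\text{ for all }v\}\right|\ll Y^{-1}\prod_vR_v^{d_v}.
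\end{equation}
Indeed, the set is empty if $\prod R_v^{d_v}<Y/C$. Otherwise the region is covered by $O(Y^{-1}\prod R_v^{d_v})$ homothetic copies, each containing at most one point of $\Lambda^*$. Next, the points of $(\Lambda^*)^n$ are at mutual distance more than $4c_0Y^{1/m}$, for a constant $c_0>0$. Poisson summation with a smooth majorant therefore shows that
\begin{equation}\label{ball}
\text{a ball of radius $R\geq Y^{-1/m}$ contains $O(Y^nR^D)$ points of $\Lambda^n$.}
\end{equation}

For a non-zero vector $\nu\in k_\infty^n$, let $\cT(\nu;t,b)$ be the number of non-zero $\xi\in(\Lambda^*)^n$ with $|\xi|\le t$ and $\dist(\xi,\R\nu)\le b$. The following lemma takes the place of a curvature hypothesis.

\begin{lemma}\label{normals}
Let $\Sigma$ be a face, and let $\nu(\bo x)$ be its unit normal, which is defined up to sign $dA$-almost everywhere. For $t>0$ and $0<b\le c_0Y^{1/m}$ we have
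$$
\int_{\bo x\in\Sigma,\ |\bo x|\le C}\cT(\nu(\bo x);t,b)\,dA\ll\frac{t\,b^{m-1}}{Y}.
$$
\end{lemma}

\begin{proof}
We may assume $t\geq b$, since otherwise the integrand vanishes. Let $\mathbb T$ be the group \eqref{torus} that preserves $\Sigma$. Let $\mathbb T_0$ be the set of $c\in\mathbb T$ with $1/2\le|c_v|\le2$ for all $v$, equipped with Haar measure. For $c\in\mathbb T_0$, the linear map $\bo x\mapsto\bar c^{\,-1}\cdot\bo x$ preserves $\Sigma$, changes lengths and areas by bounded factors, and turns the normal direction $\nu$ into $c\cdot\nu$. We make this substitution, enlarge the ball by a bounded factor and average over $c$. By (S1), it is then enough to prove that every unit vector $\nu=(\nu_1,\dots,\nu_n)$ satisfies
\begin{equation}\label{orbit}
\int_{\mathbb T_0}\cT(c\cdot\nu;t,b)\,dc\ll t\,b^{m-1}/Y .
\end{equation}

Suppose that $\xi$ is counted by $\cT(c\cdot\nu;t,b)$. After changing its sign if necessary, we have $|\xi-u(c\cdot\nu)|\le2b$ for all $u$ in a subinterval of $(0,C't]$ of length $\gg b$, where $C'$ is a constant. For given $u$ and $c$, at most one $\xi$ satisfies this inequality, and one of its $n$ coordinates is a non-zero element of $\Lambda^*$. Therefore
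$$
\cT(c\cdot\nu;t,b)\ll\frac1b\sum_{i=1}^n\int_0^{C't}\phi(uc^{\kappa_i}\nu_i)\,du,\qquad
\phi(x)=\left|\{\eta\in\Lambda^*\setminus\{0\}:|\eta-x|\le2b\}\right|.
$$
Split the integral into dyadic ranges $u=t'u'$ with $1\le u'\le2$. Since $\sum a_v>0$, the homomorphism $\R_{>0}\times\mathbb T\to k_\infty^*$ given by $(u',c)\mapsto u'c^{\kappa_i}$ is a local isomorphism with finite kernel. So the image of $du'\,dc$ on $[1,2]\times\mathbb T_0$ is bounded by a constant multiple of Lebesgue measure on a bounded set $W\subset k_\infty$.

Put $\zeta=t'\nu_i$. For a given $\eta$, the set of $w\in W$ with $|\eta-w\zeta|\le2b$ has measure $\ll\prod_v(b/(b+|\zeta_v|))^{d_v}$. It is empty unless $|\eta_v|\ll b+|\zeta_v|$ for all $v$. Hence \eqref{box} gives
$$
\int_W\phi(w\zeta)\,dw\ll b^m/Y .
$$
Thus the range belonging to $t'$ contributes $O(t'b^{m-1}/Y)$ to \eqref{orbit}. Summing over $t'$ completes the proof.
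\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
If $D=1$, then $B$ is a union of $O(1)$ intervals and the claim is clear. So let $D\geq2$. We may assume that $\eps<1/(4m(m+1))$ and, by \eqref{ball}, that $Y$ is large. Put $\ell=Y^{-1/(m+1)}$. It suffices to obtain the error $O(Y^{n+2m\eps}\ell^2(\log Y)^2)$.

\emph{Smoothing.} Let $\rho\geq0$ be a smooth radial function supported in the unit ball, with integral $1$. Put $\rho_\delta(\bo x)=\delta^{-D}\rho(\bo x/\delta)$ and
$$
N_\delta=\sum_{\bo x\in\Lambda^n}(1_B*\rho_\delta)(\bo x).
$$
As $\ell Y^{1/m}$ is a positive power of $Y$, Poisson summation gives $N_\ell=\Vol B/(\det\Lambda)^n+O(1)$. Also, $N_{\ell^2}$ differs from $|B\cap\Lambda^n|$ by at most the number of lattice points within distance $\ell^2$ of $\partial B$. It remains to bound this number, and to bound $\delta\,dN_\delta/d\delta$ for $\ell^2\le\delta\le\ell$.

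We apply (S3), with $p$ large in terms of $\eps$. By (S1) and \eqref{ball}, only $O(Y^n\ell^2)$ lattice points lie within distance $\ell$ of the part of dimension at most $D-2$. Now fix one of the graphs $\Gamma=\{(u,f(u)):u\in\Omega\}$. Take a smooth partition of unity $\chi_Q(u)=\chi((u-u_Q)/\ell)$ subordinate to the cubes $Q=u_Q+[-\ell,\ell]^{D-1}$, where $u_Q\in\ell\Z^{D-1}$. We consider only the $O(\ell^{1-D})$ cubes that meet $\Omega$.

Let $M_Q(\delta)$ be the number of lattice points within distance $\delta$ of the part of $\Gamma$ above $Q$. With $K_\delta(\bo x)=\bo x\rho_\delta(\bo x)$, let
$$
I_Q(\delta)=\sum_{\bo x\in\Lambda^n}\int_\Omega\chi_Q(u)\,\big\langle K_\delta(\bo x-(u,f(u))),(-\nabla f(u),1)\big\rangle\,du .
$$
We have $\delta\,\partial\rho_\delta/\partial\delta=-\operatorname{div}K_\delta$. So by (S3) the contribution of $\Gamma$ to $\delta\,dN_\delta/d\delta$ is $0$ or $\pm\sum_QI_Q(\delta)$. It is therefore enough to show that
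\begin{equation}\label{goal}
\sum_Q\big(M_Q(\ell^2)+|I_Q(\delta)|\big)\ll Y^{n+2m\eps}\ell^2\log Y\qquad(\ell^2\le\delta\le\ell).
\end{equation}
Since $K_\delta$ is $O(\delta^{1-D})$ and is supported in a ball of radius $\delta$, we always have $I_Q(\delta)\ll M_Q(\delta)$.

\emph{Flat cubes.} For $\ell^2\le h\le\ell$, we call $Q$ \emph{$h$-flat} if $Q\subset\Omega$ and $|\partial^\alpha f|\le h\ell^{-|\alpha|}$ on $Q$ for $2\le|\alpha|\le p$. We claim that
\begin{equation}\label{nonflat}
\text{only $O(\ell^{3-D}/h)$ cubes are not $h$-flat.}
\end{equation}
Put $R=\ell^2/h\in[\ell,1]$, so that $R^{1-|\alpha|}\le h\ell^{-|\alpha|}$. The open set $\Omega_\alpha=\{u\in\Omega:|\partial^\alpha f(u)|>R^{1-|\alpha|}\}$ contains no ball of radius $2pR$. Otherwise, by the mean value theorem, an iterated difference of some $\partial_if$, of order $|\alpha|-1$ and step $2R$, would exceed $2^{|\alpha|-1}$ in absolute value, although $|\partial_if|\le1$. So every cube that is not $h$-flat lies within distance $O(R)$ of $\partial\Omega\cup\bigcup_\alpha\partial\Omega_\alpha$. This set has bounded complexity and dimension at most $D-2$. By (S1) its neighbourhood of radius $O(R)$ has measure $O(R)$, and \eqref{nonflat} follows.

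Let $h_Q$ be the least number $2^i\ell^2\in[\ell^2,\ell]$, with $i\in\Z$, for which $Q$ is $h_Q$-flat. By \eqref{nonflat}, only $O(\ell^{2-D})$ cubes have no such number. By (S2), the part of $\Gamma$ above one of them is covered by $O(1)$ balls of radius $\ell$. By \eqref{ball}, these cubes contribute $O(Y^n\ell^2)$ to \eqref{goal}, and we discard them.

\emph{Poisson summation on a flat cube.} Let $h_Q\le\delta\le\ell$. Let $\nu_Q$ be the normal above $u_Q$, and put $\cT_Q(\delta)=\cT(\nu_Q;Y^\eps/\delta,Y^{2\eps}/\ell)$. We show that
\begin{equation}\label{MI}
M_Q(\delta)\ll Y^n\ell^{D-1}\delta\,(1+\cT_Q(\delta)),\qquad
I_Q(\delta)\ll Y^n\ell^{D-1}\big(\delta\,\cT_Q(\delta)+Y^{-1}\big).
\end{equation}
The points counted by $M_Q(\delta)$ lie in a box with one side $O(\delta)$, in the direction $\nu_Q$, and the other sides $O(\ell)$. This box has a smooth majorant whose Fourier transform is
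$$
\ll_j\ell^{D-1}\delta\,\big(1+\delta|\xi|+\ell\dist(\xi,\R\nu_Q)\big)^{-j}
$$
for every $j$. Poisson summation gives the first bound.

For the second, we note that $\widehat K_\delta(\xi)=\delta\widehat K_1(\delta\xi)$ and $\widehat K_1(0)=0$. Thus
$$
I_Q(\delta)=\frac{\delta}{(\det\Lambda)^n}\sum_{\xi\in(\Lambda^*)^n\setminus\{0\}}\int_Q\chi_Q(u)\big\langle\widehat K_1(\delta\xi),(-\nabla f(u),1)\big\rangle\,\ee^{-2\pi i\langle\xi,(u,f(u))\rangle}du .
$$
Each integral is $O(\ell^{D-1})$, and the terms with $|\xi|>Y^\eps/\delta$ are negligible because $\widehat K_1$ decays rapidly. In the other terms write $\xi=(\xi',\xi_D)$ and $u=u_Q+\ell w$. Up to a constant, $\langle\xi,(u,f(u))\rangle$ is the linear function $\ell\langle\xi'+\xi_D\nabla f(u_Q),w\rangle$ plus a remainder. The derivatives of the remainder in $w$ up to order $p$ are $O(|\xi|h_Q)=O(Y^\eps)$, and those of the amplitude up to order $p-1$ are $O(1)$. If $\xi$ is not counted by $\cT_Q(\delta)$, then
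$$
\ell\,|\xi'+\xi_D\nabla f(u_Q)|\geq\ell\dist(\xi,\R\nu_Q)>Y^{2\eps},
$$
and $p-1$ integrations by parts gain a factor $Y^{-\eps(p-1)}$. There are $O(Y^{2D})$ such $\xi$. So the second bound in \eqref{MI} holds if $p$ is large enough.

\emph{Summation.} If $h_Q\le\delta$, the normal varies by $O(\delta/\ell)$ above $Q$. So $\cT_Q(\delta)\le\cT(\nu;Y^\eps/\delta,2Y^{2\eps}/\ell)$ for each normal $\nu$ above $Q$. At almost every point, the normal of $\Gamma$ is that of one of the given faces. By our choice of $\eps$, Lemma \ref{normals} applies and gives
\begin{equation}\label{sumT}
\sum_{Q:\,h_Q\le\delta}\ell^{D-1}\delta\,\cT_Q(\delta)\ll Y^{2m\eps}\ell^{1-m}Y^{-1}=Y^{2m\eps}\ell^2 .
\end{equation}
Together with \eqref{MI} and $Y^{-1}\le\ell^2$, this bounds the terms $|I_Q(\delta)|$ in \eqref{goal} with $h_Q\le\delta$. Every other term in \eqref{goal} is $O(M_Q(h_Q))$. For each of the $O(\log Y)$ possible values $h$, there are $O(\ell^{3-D}/h)$ cubes with $h_Q=h$. This is trivial for $h=\ell^2$, and otherwise it follows from \eqref{nonflat} for $h/2$. By \eqref{MI} and \eqref{sumT} with $\delta=h$, the sum of $M_Q(h)$ over these cubes is $O(Y^{n+2m\eps}\ell^2)$. This proves \eqref{goal}.
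\end{proof}

\section{Proof of Theorem \ref{mainthm}}

For a non-zero integral ideal $\fC$, let $Z(\fC,T)$ be the set of points of $Z(T)$ whose $n$ coordinates lie in $\fC^{-1}$.

\begin{lemma}\label{ideal}
For $T\geq1$ we have, uniformly in $\fC$,
$$
|Z(\fC,T)|=\fN(\fC)^nU(T)+O\left((\fN(\fC)T)^{n-\frac2{m+1}+\eps}\right).
$$
\end{lemma}

\begin{proof}
We divide $Z(T)$ by the conditions $2^{i_v}\le F(\bo x_v)<2^{i_v+1}$, with integers $i_v\geq0$. A non-empty piece has $\prod2^{i_vd_v}\le T$, so there are $O(T^\eps)$ of them. Fix one, and multiply the component at each $v$ by $2^{-i_v}$. The piece becomes a set $B$ of bounded complexity in a ball of bounded radius about the origin. The ideal $\fC^{-1}$ becomes a lattice $\Lambda$ with
$$
\det\Lambda=2^{-s}\sqrt{|\Delta_k|}\,Y^{-1},\qquad Y=\fN(\fC)\prod_v2^{i_vd_v}\in[1,\fN(\fC)T].
$$
Let $\mathfrak d$ be the different of $k$. The dual lattice consists of the points $(d_v2^{i_v}\overline{\beta_v})_v$ with $\beta\in\fC\mathfrak d^{-1}$. So \eqref{latt} holds.

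For a tuple $\bo j=(j_v)$ put $F_{\bo j}(\bo x)=\prod_vF_{j_v}(\bo x_v)^{d_v}$. Our piece is defined by a Boolean combination of inequalities between the continuous functions $F_{\bo j}$ and positive constants. As $F_{\bo 0}$ is constant, the boundary lies in a bounded number of sets $\{F_{\bo j}=\lambda\}$ with $\bo j\neq\bo 0$ and $\lambda>0$. We have
$$
F_{\bo j}(c\cdot\bo x)=F_{\bo j}(\bo x)\prod_v|c_v|^{j_vd_v}.
$$
So each of these sets has empty interior and is invariant under a group \eqref{torus}. The rescaling commutes with the action \eqref{action}, hence their images are faces. Proposition \ref{count} now applies, with $C$ depending only on $k$ and $F$. We conclude by summing over the pieces.
\end{proof}

The coordinates of $\bo a\in k^n$ lie in $\fC^{-1}$ if and only if $\mathfrak D(\bo a)$ divides $\fC$. Following \cite[Section 6]{Ba15}, we sort the points by their denominators and apply M\"obius inversion:
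$$
N_F(X)=\sum_{\substack{\A\in\cI_S\\ \fN(\A)\le X}}\ \sum_{\B\mid\A}\mu_k(\B)\left|Z\left(\A\B^{-1},X/\fN(\A)\right)\right| .
$$
We have $\sum_{\B\mid\A}\mu_k(\B)\fN(\A\B^{-1})^n=J_n(\A)$, so the main terms from Lemma \ref{ideal} add up to $V(X)$. There are $O(X^\eps)$ pairs $(\A,\B)$, and each gives an error $O(X^{n-2/(m+1)+\eps})$. Theorem \ref{mainthm} follows.

\section{Proof of Theorem \ref{volthm}}

Put $\lambda_l=\log\fN(\fp_l)$ and $W(y)=\ee^{-ny}V(\ee^y)$. We set $E(y)=0$ for $y<0$. The function $J_n$ is multiplicative, and $J_n(\fp_l^a)=\ee^{an\lambda_l}(1-\ee^{-n\lambda_l})$ for $a\geq1$. It follows that, for $\Re z>0$,
$$
\int_0^\infty W(y)\ee^{-zy}dy=G(z),\qquad\int_0^\infty E(y)\ee^{-zy}dy=G^*(z),
$$
where $G^*$ is $G$ minus its principal part at $0$.

We write $z=\sigma+2\pi it$ with $0<\sigma\le1$, and we put $t_0=1/(2\max_l\lambda_l)<1$. The function $G^*$ is bounded for $|t|\le t_0$. For $|t|\geq t_0$ we have $G^*-G=O(1/|t|)$ and, by \eqref{hyp},
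\begin{equation}\label{sizeG}
|G(z)|\asymp\frac1{|t|}\prod_{l=1}^L\big(\sigma+\|t\lambda_l\|\big)^{-1}.
\end{equation}

\emph{The jumps.} Let $f$ be a common multiple of the residue degrees $f_l$ of the $\fp_l$. For a positive integer $a$, put $X=(p_1\cdots p_\omega)^{fa}$. The ideal $\prod_l\fp_l^{a_lf/f_l}$ has norm $X$ whenever $\sum_{\fp_l\mid p_j}a_l=a$ for each $j$. There are $\gg a^{L-\omega}$ such ideals $\A$. Each adds $J_n(\A)U(1)\gg X^n$ to the jump of $V$ at $X$. So $E$ has a jump of size $\gg y^{L-\omega}$ at $y=\log X$.

\emph{Exponents below $\vartheta(S)$.} Suppose $E(y)=O(y^\theta)$. The jumps force $\theta\geq0$. Then $G^*(z)\ll\sigma^{-1-\theta}$, and \eqref{sizeG} gives \eqref{deftheta}. Hence $\theta\geq\vartheta(S)$.

\emph{The exponent $L-1$.} Let $W_l$ be the function $W$ for the set of places $S_\infty\cup\{\fp_1,\dots,\fp_l\}$. By \eqref{UV}, $W_0(y)$ is a polynomial plus $O(\ee^{-y/2})$ for $y\geq0$. Moreover,
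$$
W_l(y)=W_{l-1}(y)+(1-\ee^{-n\lambda_l})\sum_{1\le a\le y/\lambda_l}W_{l-1}(y-a\lambda_l).
$$
Every polynomial has the form $R(y+\lambda_l)-R(y)$ with a polynomial $R$. For such a summand the sum over $a$ telescopes to $R(y)+O(1)$. By induction, $W(y)=P_1(y)+O((1+y)^{L-1})$ for some polynomial $P_1$. Since $G^*$ is bounded near $0$, the Laplace transform of $P_1-P$ is $O(\sigma^{-L})$ as $z=\sigma\to0$. So $P_1-P$ has degree at most $L-1$, and $E(y)=O(y^{L-1})$.

\emph{Exponents above $\vartheta(S)$.} Fix $\theta>\vartheta(S)$, and recall from Section \ref{deduce} that $\vartheta(S)\geq0$. Let $y$ be large, and put $\sigma=1/y$ and $\eta=y^{-|S|}$. Take a smooth function $\psi\geq0$ supported in $[0,1]$, with integral $1$, and set $E_\pm=\int\psi(u)E(y\pm\eta u)\,du$. Since $V$ is non-decreasing and $W(y)\ll y^{|S|-1}$, we have
$$
E_--O(1)\le E(y)\le E_++O(1).
$$
Fourier inversion gives
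$$
E_\pm=\int_{\R}G^*(z)\ee^{zy}\left(\int_0^1\psi(u)\ee^{\pm\eta uz}du\right)dt .
$$
The inner integral is $O(\min\{1,1/(\eta|t|)\})$, and $G^*(z)\ll y^L/|t|$ for $|t|\geq t_0$. So the ranges $|t|\le t_0$ and $|t|\geq y^{2|S|}$ contribute $O(1)$, and
\begin{equation}\label{Eint}
E(y)\ll1+\int_{t_0}^{y^{2|S|}}\prod_{l=1}^L\big(\sigma+\|t\lambda_l\|\big)^{-1}\frac{dt}t .
\end{equation}
We divide the range of integration into $O((\log y)^{L+1})$ sets of the form
$$
\{t:\ J\le t<2J,\ \ \delta_l\le\sigma+\|t\lambda_l\|<2\delta_l\text{ for all }l\},\qquad J\geq t_0,\quad\delta_l\geq\sigma .
$$
We claim that each has measure $O(\sigma^{-\theta}J\delta_1\cdots\delta_L)$.

We may suppose that $\delta_1$ is the smallest of the $\delta_l$. We may also suppose that $2\delta_1<t_0\lambda_1$, since otherwise the claim is trivial. For $t$ in the set, the integer $a$ nearest to $t\lambda_1$ then satisfies $1\le a\ll J$ and $\|a\lambda_l/\lambda_1\|\ll\delta_l$ for all $l$. If $A\geq1$ integers arise in this way, the measure is $O(A\delta_1)$. Among these integers and $0$ there are two whose difference $a'$ satisfies $1\le a'\ll J/A$. We apply \eqref{deftheta} with $t=\lceil\lambda_1\rceil a'/\lambda_1$ and with $\delta_1$ in place of $\sigma$. This gives
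$$
(J/A)\,\delta_1\cdots\delta_L\gg\delta_1^{1+\theta}\geq\delta_1\sigma^\theta,
$$
which proves the claim.

By \eqref{Eint} we obtain $E(y)\ll y^\theta(\log y)^{L+1}$. As $\theta>\vartheta(S)$ was arbitrary, Theorem \ref{volthm} is proved.

\section{Proof of Theorem \ref{dioph}}

The notation of this section is independent of the previous ones. The weighted polynomials, the widely separated weights and the truncation of logarithms all come from \cite{OA}. Proposition \ref{zero} and its proof are adapted from \cite[Section 2]{OA}, which builds on Philippon's zero estimates \cite{Ph}. There all points have the same first coordinate, while ours have distinct first coordinates.

We work with polynomials in $Y,X_1,\dots,X_g$ and with positive integers $v_0,w_0,w_1,\dots,w_g$. We put $v_i=w_i$ for $i\geq1$, and $w\alpha=\sum_{i\geq1}w_i\alpha_i$ for a multi-index $\alpha$. The \emph{degree} of $Y^hX^\alpha$ is $w_0h+w\alpha$. The derivations
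$$
D_0=Y\partial_Y+\partial_{X_1}+\dots+\partial_{X_g},\qquad D_i=\partial_{X_i}\quad(1\le i\le g)
$$
commute and do not raise the degree. The \emph{weight} of $D_0^{\gamma_0}\cdots D_g^{\gamma_g}$ is $\sum v_i\gamma_i$. Near a point $(y,x)\in\C^*\times\C^g$, the $D_i$ are the partial derivatives with respect to the local coordinates
$$
u_0=\log(Y/y),\qquad u_i=X_i-x_i-u_0 .
$$
We give $u_i$ the weight $v_i$. The \emph{index} of a polynomial at $(y,x)$ is the least weight of a monomial in its expansion in these coordinates.

\begin{proposition}\label{zero}
Let $g,N,v_0,w_0$ be positive integers with $\theta_*=(v_0/(Nw_0))^{1/(g+1)}\le1$, and let $\theta>\theta_*$. There is a constant $C$, depending only on these numbers, with the following property. Suppose that $w_i>Cw_1\cdots w_{i-1}$ for $1\le i\le g$. Take $N$ points of $\C^*\times\C^g$ with distinct first coordinates, and a positive integer $T$. Then every non-zero polynomial of degree at most $T$ has index less than $\theta T$ at one of the points.
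\end{proposition}

\begin{proof}
Choose a positive rational $\theta'<\theta_*$ with $\theta\theta'^{\,g}>\theta_*^{g+1}$, and then $\eta>0$ with $\theta'+g\eta<\theta_*$. We take $C=(g!)^2\eta^{-g}v_0$.

\emph{Step 1.} Let $Q\neq0$ have degree at most $T'$, where $T'>0$. Let $\cC\subset\C^*\times\C^g$ be an irreducible curve on which $Y$ is not constant. We show that some derivative of $Q$ of weight at most $g\eta T'$ does not vanish identically on $\cC$.

Suppose the contrary. For $0\le j\le g$, let $Z_j\subset\C^*\times\C^g$ be the common zero set of the derivatives of $Q$ of weight at most $j\eta T'$. The largest dimension of a component of $Z_j$ containing $\cC$ is non-increasing in $j$ and lies in $\{1,\dots,g\}$. So for some $j<g$ the sets $Z_j$ and $Z_{j+1}$ have a common component $Z\supset\cC$. Let $c$ be its codimension and $(\cO,\fm)$ the local ring of $\C^*\times\C^g$ along $Z$. Let $I\subset\cO$ be the $\fm$-primary ideal generated by the derivatives that define $Z_j$. Each $D_i$ gives an element of the normal space $(\fm/\fm^2)^\vee$. We call $B\subset\{0,\dots,g\}$ a \emph{basis} if the $D_b$ with $b\in B$ form a basis of this space.

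For any bases $A\subset\{1,\dots,g\}$ and $B\subset\{0,\dots,g\}$ we have
\begin{equation}\label{length}
\frac{(\eta T')^c}{c!\prod_{b\in B}v_b}\le\operatorname{length}(\cO/I)\le\frac{c!\,T'^{\,c}}{\prod_{a\in A}w_a}.
\end{equation}
For the upper bound, note that the coordinates other than the $X_a$, $a\in A$, form a transcendence basis of the function field of $Z$. Over the field that they generate, $Z$ is an isolated zero of $c$ generic linear combinations of the generators of $I$. These have degree at most $T'/w_a$ in $X_a$, and the multihomogeneous B\'ezout inequality applies.

For the lower bound, choose $f_b\in\fm$ with $D_{b'}f_b\equiv\delta_{bb'}\pmod\fm$ for $b,b'\in B$. List the multi-indices $\gamma$ supported on $B$ and of weight at most $\eta T'$ as $\gamma^{(1)},\gamma^{(2)},\dots$, with $|\gamma^{(i)}|$ non-decreasing. Their number is at least the left-hand side of \eqref{length}, which is the volume of the corresponding simplex. By Leibniz's rule the sets
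$$
I_i=\{f\in\cO:D^{\gamma^{(i')}}f\in\fm\text{ for all }i'\le i\}
$$
are ideals. They contain $I$, because $Z\subset Z_{j+1}$. The monomial $f^{\gamma^{(i)}}$ in the $f_b$ lies in $I_{i-1}$ but not in $I_i$. This proves \eqref{length}.

As $Y$ is not constant on $Z$, the derivations $D_1,\dots,D_g$ span the normal space. Let $i\geq1$ be the largest index for which $D_i$ is non-zero in it, and choose a basis $A\subset\{1,\dots,g\}$ containing $i$. If there were a basis $B\subset\{0,\dots,i-1\}$, then \eqref{length} would give $w_i\le Cw_1\cdots w_{i-1}$. Hence the $D_b$ with $b\neq i$ do not span the normal space. The form annihilating all of them is $dX_i-dY/Y$, so this form vanishes on $Z$. Restrict it to a general curve in $Z$ on which $Y$ is not constant. On the smooth projective model of that curve, $dY/Y$ has a non-zero residue and $dX_i$ has none. This is a contradiction.

\emph{Step 2.} For an irreducible curve $\cC\subset\C^*\times\C^g$, put
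$$
d(\cC)=\sum_\wp\max\Big\{0,-\frac{\ord_\wp Y}{w_0},-\frac{\ord_\wp X_1}{w_1},\dots,-\frac{\ord_\wp X_g}{w_g}\Big\},\qquad
\mu(\cC)=\sum_\wp\min_{0\le i\le g}\frac{\ord_\wp u_i}{v_i}.
$$
The first sum runs over all points of the smooth projective model of $\cC$. The second runs over those lying above the $N$ given points, with the corresponding local coordinates. We claim that
\begin{equation}\label{curve}
\theta'\mu(\cC)\le d(\cC).
\end{equation}

If $Y$ is constant on $\cC$, then $\cC$ contains at most one of the given points, say $(y,x)$. Some $u_i=X_i-x_i$ is a non-constant function on $\cC$. Comparing its zeros and poles gives $\mu(\cC)\le d(\cC)$.

Now suppose that $Y$ is not constant. For large $T'$ there is a non-zero polynomial of degree at most $T'$ with index at least $(\theta'+g\eta)T'$ at all $N$ points. Indeed, the ratio of the number of conditions to the number of coefficients tends to $((\theta'+g\eta)/\theta_*)^{g+1}<1$. By Step 1, one of its derivatives has index at least $\theta'T'$ at all the points and does not vanish identically on $\cC$. This derivative has at least $\theta'T'\mu(\cC)$ zeros and at most $T'd(\cC)$ poles on the model of $\cC$. This proves \eqref{curve}.

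\emph{Step 3.} Choose a positive integer $R$ such that $R/w_i$ and $\theta'R/v_i$ are integers for $0\le i\le g$. Compactify $\C^{g+1}$ to the weighted projective space $\mathbb P(1,w_0,\dots,w_g)$, and let $\cL=\cO(R)$. This line bundle is generated by $1$, $Y^{R/w_0}$ and the $X_i^{R/w_i}$. So its degree on the closure of $\cC$ is $R\,d(\cC)$. We also have $(\cL^{g+1})=R^{g+1}/(w_0\cdots w_g)$.

Let $\mathcal J$ be the ideal sheaf that is trivial away from the $N$ points, and whose completion at each of them is generated by the $u_i^{\theta'R/v_i}$. The sum of its multiplicities is
$$
\mathfrak e=\frac{N(\theta'R)^{g+1}}{v_0\cdots v_g}=(\theta'/\theta_*)^{g+1}(\cL^{g+1}).
$$
Let $\pi$ be the blow-up of $\mathcal J$ and $E$ its exceptional divisor. Then $((-E)^{g+1})=-\mathfrak e$ by \cite[Section 1.6.B]{Laz}, and the mixed products of $E$ and $\pi^*\cL$ vanish.

The divisor $\pi^*\cL-E$ is nef. Indeed, its degree on the strict transform of $\cC$ is $R\,d(\cC)-\theta'R\,\mu(\cC)\geq0$ by \eqref{curve}. On curves contracted by $\pi$ the divisor $-E$ is ample, and all remaining curves are disjoint from $E$.

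Suppose now that $Q\neq0$ has degree at most $T$ and index at least $\theta T$ at all $N$ points. For a large integer $a$, the power $Q^{aR}$ is a section of $\cL^{aT}\otimes\mathcal J^b$ with $b=\lfloor aT\theta/\theta'\rfloor-g-1$. So $aT\pi^*\cL-bE$ is effective. By Kleiman's theorem \cite[Theorem 1.4.9]{Laz}, its product with $(\pi^*\cL-E)^g$ is non-negative, that is, $aT(\cL^{g+1})\geq b\,\mathfrak e$. Letting $a\to\infty$ gives $\theta\theta'^{\,g}\le\theta_*^{g+1}$, contrary to the choice of $\theta'$.
\end{proof}

We can now prove Theorem \ref{dioph}. Put $\lambda_l=\log p_l$. These numbers are irrational. So if the theorem fails, there is an $\eps>0$ such that $\prod_l\|q\lambda_l\|\le q^{-1-\eps}$ for infinitely many $q$. Write $\|q\lambda_l\|=q^{-x_l}$, and round $\min\{x_l,1+\eps\}$ down to a multiple of $\eps/(2\omega)$. One rounded vector occurs infinitely often. After reordering the primes, we obtain numbers
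$$
\nu_1\geq\dots\geq\nu_\omega\geq1,\qquad\nu_1+\dots+\nu_\omega>\omega+1,
$$
and infinitely many $q$ for which there are integers $a_l$ with
\begin{equation}\label{approx}
|\lambda_l-a_l/q|\le q^{-\nu_l}\qquad(1\le l\le\omega).
\end{equation}

\emph{Parameters.} For $0<\rho<1$, put $\theta_l=\rho^{\omega+1-l}$ for $1\le l\le\omega$, and let $\rho^{\omega+1}<\theta_0<\theta_1$. Define
$$
G_l=\sum_{i=l+1}^\omega\nu_i(\theta_i-\theta_{i-1})\qquad(0\le l\le\omega).
$$
At $\theta_0=\rho^{\omega+1}$, the quotient $G_0/(1-\theta_0)$ tends to $\sum\nu_l/(\omega+1)>1$ as $\rho\to1$. So we can fix $\rho$, $\theta_0$ and $0<\eta\le1/3$ such that
\begin{equation}\label{slack}
G_0\geq1-\theta_0+(\omega+5)\eta .
\end{equation}
We also fix $\rho_1>\rho$ with $\rho_1^{\omega+1}<\theta_0$.

Next we take a large integer $g$ and put
$$
K=\lfloor\rho_1^{-g}\rfloor,\qquad N=K^\omega,\qquad v_0=g^2,\qquad w_0=Kg^2 .
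$$
Then $\theta_*=K^{-(\omega+1)/(g+1)}$ tends to $\rho_1^{\omega+1}$, so $\theta_*<\theta_0$ for large $g$. We choose solutions $(q_i,a_{i1},\dots,a_{i\omega})$ of \eqref{approx}, for $1\le i\le g$, such that the integers $w_i=\lfloor\log q_i\rfloor$ satisfy the hypothesis of Proposition \ref{zero} with $\theta=\theta_0$. Finally, $T$ is a large integer. The estimates below hold when $g$ is large, $w_1$ is large in terms of $g$, and $T$ is large in terms of all the rest.

Let $\eps_l\in\R^g$ have coordinates $\eps_{il}=a_{il}/q_i-\lambda_l$, so that $|\eps_{il}|\le\ee^{-\nu_lw_i}$. For $j\in\{0,\dots,K-1\}^\omega$ and $0\le l\le\omega$, put
$$
z_j=\sum_{l'=1}^\omega j_{l'}\lambda_{l'},\qquad u^{(l)}_j=\sum_{l'=l+1}^\omega j_{l'}\eps_{l'},\qquad y_j=\ee^{z_j},\qquad x_j=z_j\bo 1+u_j^{(0)},
$$
where $\bo 1=(1,\dots,1)$. The $y_j$ are $N$ distinct positive integers, and the $i$-th coordinate of $x_j$ lies in $q_i^{-1}\Z$. For fixed $l$, the vector $u^{(l)}_j$ takes at most $K^{\omega-l}$ values. Its coordinates are at most $1$ in absolute value.

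\emph{The auxiliary polynomial.} Consider
$$
Q=\sum_{w_0h+w\alpha\le T}c_{h,\alpha}\,Y^h\prod_{i=1}^g(q_iX_i)^{\alpha_i},\qquad c_{h,\alpha}\in\Z,\quad|c_{h,\alpha}|\le\ee^{\eta T},
$$
and the entire functions
$$
f_{l,j,\beta}(z)=\frac1{\beta!}(\partial_X^\beta Q)\big(\ee^z,z\bo 1+u_j^{(l)}\big).
$$
Put $R=1+K\sum\lambda_l$. For $|z|\le\ee R$, the factor multiplying $c_{h,\alpha}$ in $f_{l,j,\beta}(z)$ is at most
$$
\ee^{\ee Rh}\prod_i\big(q_i(\ee R+2)\big)^{\alpha_i}\le\ee^{(1+\eta)T}
$$
in absolute value, because $R/w_0=O(g^{-2})$ and $|\alpha|\le T/w_1$. Therefore
\begin{equation}\label{trivial}
|f_{l,j,\beta}(z)|\le\ee^{(1+3\eta)T}\le\ee^{2T}\qquad(|z|\le\ee R).
\end{equation}

Put $A=\nu_1+3$. Consider the Taylor coefficients at $0$, of order less than $AT$, of the functions $f_{l,j,\beta}(Rz)$ with $1\le l\le\omega$ and $w\beta<\theta_lT$. They are real linear forms in the $c_{h,\alpha}$, with values bounded by $\ee^{2T}$. As $T\to\infty$, the number of these forms divided by the number of unknowns is at most
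$$
A(g+1)w_0\sum_{l=1}^\omega K^{\omega-l}\theta_l^g+o(1)=A(g+1)g^2\sum_{l=1}^\omega(K\rho^g)^{\omega+1-l}+o(1).
$$
Since $K\rho^g\le(\rho/\rho_1)^g$, this is less than $\eta/(A+3)$ for large $g$. Let the unknowns run through $\{0,\dots,\lfloor\ee^{\eta T}\rfloor\}$, and divide the range of each form into at most $\ee^{(A+3)T}$ intervals of length at most $\ee^{-AT}$. By the box principle there is a $Q\neq0$ as above for which all the forms are at most $\ee^{-AT}$ in absolute value.

By \eqref{trivial} and Cauchy's inequality, the Taylor coefficient of $f_{l,j,\beta}(Rz)$ of any order $b$ is at most $\ee^{2T-b}$. Summing the series, we get
\begin{equation}\label{small}
|f_{l,j,\beta}(z)|\le\ee^{-\nu_1T}\qquad(|z|\le R,\quad1\le l\le\omega,\quad w\beta<\theta_lT).
\end{equation}

\emph{Moving to the rational points.} We show by descending induction on $l=\omega,\dots,1$ that, for all $j$, all $\beta$ and $|z|\le R$,
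\begin{equation}\label{ind}
\log|f_{l,j,\beta}(z)|\le\big(1-G_l+(\omega-l+3)\eta\big)T+\nu_l(w\beta-\theta_lT).
\end{equation}
For $w\beta<\theta_lT$ this follows from \eqref{small}, because $G_l+\nu_l\theta_l\le\nu_1$. For $l=\omega$ and $w\beta\geq\theta_\omega T$ it follows from \eqref{trivial}.

Suppose that \eqref{ind} holds for some $l\geq1$. Taylor's formula gives
$$
f_{l-1,j,\beta}=\sum_\gamma\binom{\beta+\gamma}{\beta}f_{l,j,\beta+\gamma}\prod_{i=1}^g(j_l\eps_{il})^{\gamma_i}.
$$
Only terms with $w(\beta+\gamma)\le T$ occur, and there are at most $(T+1)^g$ of them. In each, the binomial coefficient is at most $2^{T/w_1}$ and the product is at most $K^{T/w_1}\ee^{-\nu_lw\gamma}$ in absolute value. We have $(T+1)^g(2K)^{T/w_1}\le\ee^{\eta T}$ and $G_l+\nu_l\theta_l=G_{l-1}+\nu_l\theta_{l-1}$. Hence
\begin{equation}\label{step}
\log|f_{l-1,j,\beta}(z)|\le\big(1-G_{l-1}+(\omega-l+4)\eta\big)T+\nu_l(w\beta-\theta_{l-1}T).
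\end{equation}
If $l\geq2$ and $w\beta\geq\theta_{l-1}T$, this implies \eqref{ind} for $l-1$, since $\nu_l\le\nu_{l-1}$. The induction is complete.

We now use \eqref{step} with $l=1$, together with \eqref{slack} and $\nu_1\geq1$. Writing $q^\beta=\prod q_i^{\beta_i}\geq\ee^{w\beta}$, we obtain
\begin{equation}\label{final}
q^{-\beta}|f_{0,j,\beta}(z)|\le\ee^{-2\eta T}\qquad(|z|\le R,\quad w\beta\le\theta_0T).
\end{equation}

\emph{Conclusion.} By Proposition \ref{zero}, $Q$ has index less than $\theta_0T$ at some point $(y_j,x_j)$. We replace the local coordinate $u_0$ by $\tau=\ee^{u_0}-1$, again of weight $v_0$. This does not alter the index. With $u=(u_1,\dots,u_g)$, the expansion of $Q$ at this point is
\begin{equation}\label{expansion}
Q\big(y_j(1+\tau),\,x_j+u+\log(1+\tau)\bo 1\big)=\sum_\beta f_{0,j,\beta}\big(z_j+\log(1+\tau)\big)u^\beta .
\end{equation}
Let $\xi\neq0$ be the coefficient of a monomial $\tau^bu^\beta$ of least weight, so that $v_0b+w\beta<\theta_0T$. By \eqref{final} and Cauchy's inequality on the circle $|\tau|=1/2$,
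$$
|q^{-\beta}\xi|\le2^{T/g^2}\ee^{-2\eta T}.
$$

On the left of \eqref{expansion}, replace $\log(1+\tau)$ in the argument $X_i$ by its Taylor polynomial of degree $b_i=\lfloor w_i/v_0\rfloor$. This amounts to adding to $u_i$ a series all of whose terms have weight greater than $w_i$. So the terms of least weight do not change, and neither does $\xi$. Now $Q$ is a polynomial in $Y$ and the $q_iX_i$ with integer coefficients, and these variables take integer values at $(y_j,x_j)$. Also, $u_i$ occurs only through $q_iu_i$. Hence $q^{-\beta}\xi$ is a non-zero rational number whose denominator is at most
$$
\prod_{i=1}^g\operatorname{lcm}(1,\dots,b_i)^{\lfloor T/w_i\rfloor}\le\prod_{i=1}^g4^{b_iT/w_i}\le4^{T/g}.
$$
It follows that $\ee^{2\eta}\le4^{1/g}\,2^{1/g^2}$, which is false for large $g$. This proves Theorem \ref{dioph}.

\end{document}
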